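# The inverse boundary problem for the magnetic Schrödinger operator at critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, we prove that the Cauchy data of $-(\nabla+iA)^2+q$ determine $dA$ and $q$ when $A\in L^n$ and $q\in W^{-1,n}$. These are the scale-invariant classes. The coefficients may be complex and arbitrarily large. Earlier theorems required $A$ to be bounded, or, for $n=3$, to be small in $W^{s,3}$ with $s>0$. As a consequence, a real drift in $L^n$ is determined by boundary measurements.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be bounded and open. We consider $L_{A,q}=-(\nabla+iA)^2+q$, where

$$q=\operatorname{div}F+V,\qquad A,F\in L^n(\Omega;\mathbb C^n),\quad V\in L^{n/2}(\Omega;\mathbb C).\tag{1.1}$$

We extend $A,F,V$ by zero and regard $q$ as a distribution on $\mathbb R^n$. This class contains every $q\in W^{-1,n}$ with compact support in $\Omega$.

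For $u,v$ in $H^1(\mathbb R^n)|_\Omega$, put

$$\mathfrak B(u,v)=\int_\Omega(\nabla u+iAu)\cdot(\nabla v-iAv)-F\cdot\nabla(uv)+Vuv .$$

Such a $u$ is a solution if $\mathfrak B(u,\cdot)$ vanishes on $H^1_0(\Omega)$. The *Cauchy data set* $\mathcal C_{A,q}$ consists of the pairs $(u \bmod H_0^1(\Omega),\ \mathfrak B(u,\cdot))$ with $u$ a solution. If $\Omega$ is Lipschitz and the Dirichlet problem is uniquely solvable, this set is the graph of the Dirichlet-to-Neumann map.

**Theorem 1.** *Let $(A_1,q_1)$ and $(A_2,q_2)$ satisfy (1.1), and suppose $\mathcal C_{A_1,q_1}=\mathcal C_{A_2,q_2}$. Then $q_1=q_2$, and $A_1-A_2=\nabla\psi$ for a compactly supported $\psi\in W^{1,n}(\mathbb R^n)$. In particular $dA_1=dA_2$.*

**Corollary 2.** *A drift $b\in L^n(\Omega;\mathbb R^n)$ is determined by the Cauchy data of $-\Delta+b\cdot\nabla$, defined through the form $\int_\Omega\nabla u\cdot\nabla v+(b\cdot\nabla u)v$.*

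### Previous results

Sylvester and Uhlmann [SU] treated $A=0$. Sun [S] treated small magnetic fields, and Nakamura, Sun and Uhlmann [NSU] removed the smallness assumption for smooth coefficients. After improvements by Tolmasky, Panchenko and Salo, the best results known to me are the following.

* Krupchyk and Uhlmann [KU1] proved uniqueness for $A,q\in L^\infty$ and $n\ge3$.
* Haberman [H2] proved it for $n=3$, with $A$ small in $W^{s,3}$ for some $s>0$ and $q\in W^{-1,3}$, both supported inside a ball.

Haberman identified $L^n\times W^{-1,n}$ as the scale-invariant class. He left open the removal of the smallness assumption and of the extra derivatives, which he expected to be possible at least for $A\in L^{3+\varepsilon}$. Theorem 1 removes both, at the endpoint and in all dimensions. To my knowledge, uniqueness for general $A\in L^p$ was not known for any finite $p$, even with $q=0$.

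For conductivities in $W^{1,n}$, which correspond to $A=0$, uniqueness is due to Haberman [H1] for $n=3,4$ and to Chen, Jiang, Liu and Tao [C1] for $n\ge5$. See [C2, L] for rougher conductivities. Earlier results on drifts cover $C^{0,\gamma}$ with $\gamma>2/3$ [P] and $H^1\cap L^\infty$ [KU2].

### Method

Haberman and Tataru [HT] averaged the source term of the complex geometrical optics equation over the complex frequency. The key idea of Nguyen and Spirn [NS, §5] is to average also a quadratic Fourier-side bound for the *kernel* of the operator, after splitting the coefficient into a smooth part and a small part. We use this idea in Hilbert–Schmidt form (Lemma 5). As in [C1], we construct families of solutions outside a subspace of small dimension and then take a trace. Averaged Hilbert–Schmidt bounds related to Lemma 5 appear in [C1, C2, L].

A magnetic term does not become a small perturbation at large frequency, and solutions are not close to harmonic exponentials. Three new steps deal with this.

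1. We invert the full conjugated operator outside a small subspace, using only a density statement for $\bar\partial$ on planes (Proposition 7).
2. We construct exact solutions whose amplitudes are merely measurable across planes (Proposition 8). We can therefore discard the planes on which $A$ is large.
3. We prove an averaged trace inequality for arbitrary families of solutions (Proposition 9). This reaches the endpoint class for $q$.

Apart from textbook analysis, the only result we quote is Cwikel's inequality [Cw] for singular values: for $n\ge3$,

$$s_j\big(w(x)g(D)\big)\le C_n\,j^{-1/n}\|w\|_{L^n}\|g\|_{L^{n,\infty}}.\tag{1.2}$$

## 2. Reductions

After a dilation, $\overline\Omega\subset B_1$, where $B_r=B(0,r)$. Fix real cutoffs $\chi\in C_c^\infty(B_2)$, equal to $1$ near $\overline B_1$, and $\chi_1\in C_c^\infty(B_3)$, equal to $1$ on $B_2$. We write $\langle f,v\rangle=\int f\bar v$. The Fourier transform is unitary, and *spectrum* means Fourier support.

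A *lower order operator* is an operator

$$Mu=b\cdot\nabla u-\operatorname{div}(cu)+c_0u$$

with compactly supported $b,c,c_0\in L^n$. Put $\beta_M=(b-c)/2$. This class is closed under adjoints, with $\beta_{M^*}=-\overline{\beta_M}$, and under multiplication by smooth cutoffs. For compactly supported $G\in L^n$, it contains multiplication by $\operatorname{div}G$, namely $u\mapsto\operatorname{div}(Gu)-G\cdot\nabla u$.

Given (1.1), the field $G=F+\chi_1\nabla\Delta^{-1}(A\cdot A+V)$ lies in $L^n$ by the Hardy–Littlewood–Sobolev inequality. Hence in $B_2$,

$$L_{A,q}=-\Delta+M,\qquad b=-iA-G,\quad c=iA-G,\quad c_0=0,\quad \beta_M=-iA.\tag{2.1}$$

Write $L_j=L_{A_j,q_j}$. We say that $L_1$ *matches* $L_2$ if every $H^1_{loc}(B_2)$ solution of $L_1u=0$ agrees, outside a compact subset of $B_1$, with an $H^1_{loc}(B_2)$ solution of $L_2u'=0$.

**Lemma 3.**

(a) *If the Cauchy data sets agree, then $L_1$ matches $L_2$.*

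(b) *If $L_1$ matches $L_2$, then $\langle(L_1-L_2)u,v\rangle=0$ whenever $u,v\in H^1_{loc}(B_2)$ satisfy $L_1u=L_2^*v=0$.*

(c) *Suppose $L_1$ matches $L_2$, and $A_1-A_2=\nabla\psi$ with $\psi\in W^{1,n}$ compactly supported in $B_1$. Then $L_1$ matches $L_{A_1,q_2}$.*

*Proof.* (a) Replace $u|_\Omega$ by the solution for $L_2$ with the same Cauchy data. The resulting function $u'$ differs from $u$ by an element of $H_0^1(\Omega)$. Since $\mathfrak B_2(u',\cdot)=\mathfrak B_1(u,\cdot)$, it solves $L_2u'=0$ in $B_2$.

(b) We have $(L_1-L_2)u=L_2(u'-u)$, and $u'-u$ has compact support.

(c) Since $e^{-i\psi}$ may be unbounded, we first show that $u'\in W^{1,r}_{loc}$ for $2<r<\min(n,\frac{2n}{n-2})$.

Let $M'$ be obtained by restricting the coefficients (2.1) of $L_2$ to a small ball $B\Subset B_2$. By the Sobolev, Hardy–Littlewood–Sobolev and Calderón–Zygmund inequalities, $(-\Delta)^{-1}M'$ has norm at most $C(\|b\|_{L^n(B)}+\|c\|_{L^n(B)})<1$ on both $\dot W^{1,2}$ and $\dot W^{1,r}$. For $\varphi\in C_c^\infty(B)$, the function $(-\Delta+M')(\varphi u')=[L_2,\varphi]u'$ is in $L^2$ and has compact support. Its Newtonian potential therefore lies in both spaces. The Neumann series gives $\varphi u'\in\dot W^{1,r}$.

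By Trudinger's inequality, $e^{|\psi|}\in L^s_{loc}$ for all $s<\infty$. Also $\nabla u'-iu'\nabla\psi\in L^r_{loc}$. Thus $u''=e^{-i\psi}u'\in H^1_{loc}$, and $e^{-i\psi}\varphi\in H^1$ for every test function $\varphi$. Finally,

$$(\nabla+iA_1)u''\cdot(\nabla-iA_1)\varphi=(\nabla+iA_2)u'\cdot(\nabla-iA_2)(e^{-i\psi}\varphi).$$

So $L_{A_1,q_2}u''=0$. ∎

## 3. Function spaces and two estimates

In Sections 3–6, $L=-\Delta+M$ with $M$ any lower order operator, and $\beta=\beta_M$.

Let $T$ be a large power of $2$, and put

$$N=T^{n-2},\qquad\delta=1-2/n.$$

Choose $\tau$ uniformly in $[T,2T]$ and, independently, a Haar-distributed $O\in O(n)$. Put $\theta=Oe_1$. We write $\mathbb E$ for expectation. Implicit constants never depend on $T,\tau,O$.

Set $L_{\pm\tau}=e^{\mp\tau\theta\cdot x}Le^{\pm\tau\theta\cdot x}$, and define $M_{\pm\tau}$ in the same way. Then

$$L_\tau=p(D)+M_\tau,\qquad p(\xi)=|\xi|^2-\tau^2-2i\tau\theta\cdot\xi .$$

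Let $\xi'$ be the projection of $\xi$ to $\theta^\perp$. The distance from $\xi$ to the zero set of $p$ is

$$d(\xi)=\big((\theta\cdot\xi)^2+(|\xi'|-\tau)^2\big)^{1/2}.$$

From $p=(\theta\cdot\xi-i\tau)^2+|\xi'|^2$ and elementary geometry,

$$|p(\xi)|\asymp d(\xi)(T+|\xi|),\qquad T+|\xi|\asymp T+d(\xi),\qquad|\{d\le s\}|\lesssim Ns^2+s^n.\tag{3.1}$$

Let $X$ and $Y$ be $H^1(\mathbb R^n)$ and $H^{-1}(\mathbb R^n)$ with the norms

$$\|u\|_X=\|(1+d)\hat u\|_2,\qquad\|f\|_Y=\|(T+|\xi|)^{-1}\hat f\|_2.$$

Neither changes when $\theta$ is replaced by $-\theta$. Since $d$ is $1$-Lipschitz, multiplication by $\chi$ is uniformly bounded on $X$. Also

$$\|f\|_Y\le T^{-1}\|f\|_2,\qquad|\langle f,v\rangle|\lesssim T\|f\|_Y\|v\|_X.\tag{3.2}$$

The last factor $T$ can be omitted if $v$ has spectrum in $\{d\ge T/8\}$.

For an operator $S$ from a Hilbert space $H$ into $X$, we write $\|S\|_X$ for its operator norm and

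$$|S|_X=N^{-1/2}\|S\|_{HS}$$

for its normalized Hilbert–Schmidt norm. Subscripts $Y$ and $2$ indicate the targets $Y$ and $L^2$. For two Hilbert–Schmidt operators on $H$ with dual targets, put

$$\operatorname{tr}(S,\tilde S)=N^{-1}\sum_j\langle Sh_j,\tilde Sh_j\rangle,$$

where $(h_j)$ is any orthonormal basis of $H$.

**Lemma 4.** *For $1\le\nu\le T$, let $X_\nu\subset X$ consist of the functions with spectrum in $\{1+d\ge\nu\}$, so that $X_1=X$. Let $K$ be either multiplication by $w\in L^n$, from $X_\nu$ to $L^2$, or $M_\tau:X_\nu\to Y$. Let $\Gamma$ be the sum of the $L^n$ norms of its coefficients. Then*

$$s_j(K)\lesssim\Gamma\nu^{-\delta}(N/j)^{1/n},\tag{3.3}$$

$$|KS|\lesssim\Gamma\nu^{-\delta}\|S\|_X^{1-\delta}|S|_X^{\delta}\qquad\text{for }S:H\to X_\nu .\tag{3.4}$$

*Proof.* By (3.1), the function $g=(1+d)^{-1}1_{1+d\ge\nu}$ satisfies

$$\|g\|_{L^{n,\infty}}^n\lesssim\sup_{s\ge\nu}(Ns^{2-n}+1)\lesssim N\nu^{2-n}.$$

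So (1.2) gives (3.3) for multiplication. The same bound handles the terms of $M_\tau$ containing $c$ and $c_0$, because $\nabla+\tau\theta:L^2\to Y$ is uniformly bounded.

For $b\cdot(\nabla+\tau\theta)$, split the input at $|\xi|=10T$. On low frequencies, $T^{-1}(\nabla+\tau\theta)$ is bounded on $X_\nu$, and we use the multiplication bound and (3.2). On high frequencies, $\nabla+\tau\theta:X\to L^2$ is bounded. By (1.2) applied to the adjoint, $b:L^2\to Y$ has singular values $\lesssim\|b\|_nj^{-1/n}$. This suffices because $\nu^{-\delta}N^{1/n}\ge1$.

For (3.4), put $\gamma=\Gamma\nu^{-\delta}$. By (3.3), the squares of the singular values of $K$ that exceed $t$ sum to at most $CN\gamma^nt^{2-n}$. Hence

$$|KS|\lesssim\gamma^{n/2}t^{1-n/2}\|S\|_X+t|S|_X.$$

Take $t=\gamma(\|S\|_X/|S|_X)^{2/n}$. ∎

For a function $h$ on frequency space, define

$$\mathcal K(\mu,\mu';h)^2=\frac1N\iint_{d(\xi)\le2\mu,\ d(\eta)\le2\mu'}|h(\eta-\xi)|^2\,d\xi\,d\eta.$$

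If an operator has Fourier kernel bounded by $|h(\eta-\xi)|$, then $\mathcal K$ bounds its normalized Hilbert–Schmidt norm between these two frequency regions.

**Lemma 5 (averaging the kernel).** *If $1\le\mu,\mu'\le T$ and $h$ does not depend on $(\tau,O)$, then*

$$\mathbb E\,\mathcal K(\mu,\mu';h)^2\lesssim(\mu\mu')^2\int|h(k)|^2|k|^{-2}\,dk .$$

*Proof.* By symmetry assume $\mu'\le\mu$. It suffices to show, for each $k\ne0$, that

$$\mathbb E\,|\{\xi:d(\xi)\le2\mu',\ d(\xi+k)\le2\mu\}|\lesssim N(\mu\mu')^2|k|^{-2}.$$

For $|k|\le8\mu$ this follows from (3.1).

Otherwise the set is empty unless $|\theta\cdot k|\le4\mu$, which has probability $\lesssim\mu/|k|$. For such $\theta$ we have $|k'|\ge|k|/2$, and every point of the set satisfies

$$|\theta\cdot\xi|\le2\mu',\quad \big|\tau-|\xi'|\big|\le2\mu',\quad|\xi'|\le4T,\quad\big|2\xi'\cdot k'+|k'|^2\big|\le32\mu T.$$

Averaging in $\tau$ gives a factor $\mu'/T$, and integrating in $\theta\cdot\xi$ gives a factor $\mu'$. The last two conditions confine $\xi'$ to a set of volume $\lesssim T^{n-2}\mu T/|k|$. Multiplying the four factors proves the claim. ∎

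## 4. Solvability outside a small subspace

Let $\mathcal Z$ be the set of vectors $\zeta=\theta+i\omega$ with $\theta,\omega$ orthonormal, with its invariant probability measure. Let $\Pi_\zeta=\operatorname{span}(\theta,\omega)$. Write $x=z+y$ with $z\in\Pi_\zeta$ and $y\perp\Pi_\zeta$, and identify $z$ with $\theta\cdot x+i\omega\cdot x$. Then $\zeta\cdot\nabla=2\partial_{\bar z}$. Put

$$\mathcal T_\zeta=-2(\zeta\cdot\nabla-\zeta\cdot\beta).$$

Direct calculation gives

$$\begin{aligned}M_\tau(e^{i\tau\omega\cdot x}r)&=e^{i\tau\omega\cdot x}\big(2\tau(\zeta\cdot\beta)r+Mr\big),\\ L_\tau(e^{i\tau\omega\cdot x}r)&=e^{i\tau\omega\cdot x}\big(\tau\mathcal T_\zeta r+Lr\big).\end{aligned}\tag{4.1}$$

Moreover $\|e^{i\tau\omega\cdot x}f\|_Y\asymp\|f\|_Y$ and $\|e^{i\tau\omega\cdot x}r\|_X\lesssim\|r\|_{H^1}$.

On each plane $y+\Pi_\zeta$ on which $\beta\in L^n$, define

$$\phi_\zeta(z+y)=\frac1{2\pi}\int_{\Pi_\zeta}\frac{\zeta\cdot\beta(z'+y)}{z-z'}\,dz',\tag{4.2}$$

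where $dz'$ is area measure. Then $\zeta\cdot\nabla\phi_\zeta=\zeta\cdot\beta$. Since $n>2$, Hölder's inequality and Plancherel's theorem give

$$\|\phi_\zeta\|_{L^\infty(y+\Pi_\zeta)}+\|\nabla_z\phi_\zeta\|_{L^2(y+\Pi_\zeta)}\lesssim\|\beta\|_{L^n(y+\Pi_\zeta)}.\tag{4.3}$$

**Lemma 6.** *For each $\zeta$, the restrictions to $B_2$ of the functions $\mathcal T_\zeta r$, $r\in C_c^\infty(\mathbb R^n)$, are dense in $L^2(B_2)$.*

*Proof.* Suppose $g\in L^2(B_2)$, extended by zero, satisfies $\int g\,\mathcal T_\zeta r=0$ for all $r$. Then $\zeta\cdot\nabla g=-(\zeta\cdot\beta)g$ in $\mathbb R^n$.

By Fubini's theorem, on almost every plane parallel to $\Pi_\zeta$ this equation holds with $g\in L^2$ and $\beta\in L^n$. On such a plane $g\in W^{1,2n/(n+2)}$, by ellipticity of $\partial_{\bar z}$. The product rule and (4.3) show that $e^{\phi_\zeta}g$ is entire. It has compact support, so $g=0$. ∎

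**Proposition 7.** *For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For all large $T$ and all $\tau,\theta$, there are an operator $R:Y\to X$ of norm at most $C_\varepsilon$ and a closed subspace $Y_0\subset Y$ of codimension at most $\varepsilon N$ such that*

$$L_\tau Rf=f\quad\text{in }B_2\qquad(f\in Y_0).$$

*Proof.* **Away from the zero set of $p$.** By (3.1), the multiplier $R_1=p^{-1}1_{d>\nu}$ maps $Y$ to $X_\nu$ with norm $O(1)$. We have

$$L_\tau R_1=1_{d>\nu}(D)+E_1,\qquad E_1=M_\tau R_1.$$

By (3.3), $E_1:Y\to Y$ has at most $C\nu^{2-n}N$ singular values above $1/4$. Fix $\nu$, independently of $T$, so that this number is at most $\varepsilon N/3$.

**Near the zero set.** For $T>\nu$, each $\xi$ with $d(\xi)\le\nu$ can be written as $\xi=\tau\omega+s$, where $\omega=\xi'/|\xi'|$ and $|s|\le\nu$. The pairs $(\zeta,s)$ range over a compact set independent of $T$. For fixed $r$, the function $\mathcal T_\zeta r-e^{is\cdot x}\in L^2(B_2)$ depends continuously on $(\zeta,s)$.

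Given $\sigma>0$, Lemma 6 and compactness therefore give a finite set $\mathcal F\subset C_c^\infty$, independent of $T,\tau,\theta$, and a Borel choice $r_\xi\in\mathcal F$ such that

$$\|\mathcal T_\zeta r_\xi-e^{is\cdot x}\|_{L^2(B_2)}\le\sigma.$$

Define

$$R_2g=(2\pi)^{-n/2}\int_{d\le\nu}\tau^{-1}e^{i\tau\omega\cdot x}r_\xi\,\hat g(\xi)\,d\xi,$$

$$E_2g=(2\pi)^{-n/2}\int_{d\le\nu}e^{i\tau\omega\cdot x}\Big(1_{B_2}(\mathcal T_\zeta r_\xi-e^{is\cdot x})+\tau^{-1}Lr_\xi\Big)\hat g(\xi)\,d\xi .$$

By (4.1), $L_\tau R_2g=1_{d\le\nu}(D)g+E_2g$ in $B_2$.

The squared Hilbert–Schmidt norm of an integral operator is the integral of the squared norms of its columns. The domain of integration has volume $\lesssim\nu^2N$, and $T+|\xi|\asymp T$ on it. So, as operators defined on $Y$,

$$|R_2|_X\lesssim\nu\max_{r\in\mathcal F}\|r\|_{H^1},\qquad|E_2|_Y\lesssim\nu\Big(\sigma+\max_{r\in\mathcal F}\|Lr\|_Y\Big).$$

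Each $Lr$ is a fixed element of $H^{-1}$, so $\|Lr\|_Y\to0$ as $T\to\infty$.

Choose $\sigma$ small and then $T$ large. Then $E_2$ has at most $\varepsilon N/3$ singular values above $1/4$. For a suitable $C'_\varepsilon$, the operator $R_2$ has at most $\varepsilon N/3$ singular values above $C'_\varepsilon$.

**Conclusion.** We can now write $E_1+E_2=E'+E''$ and $R_1+R_2=R'+R''$, where

$$\|E'\|\le\tfrac12,\qquad\|R'\|\le C+C_\varepsilon',\qquad\operatorname{rank}E''+\operatorname{rank}R''\le\varepsilon N.$$

For $g\in\ker E''\cap\ker R''$ we have $L_\tau R'g=(I+E')g$ in $B_2$. Take $R=R'(I+E')^{-1}$ and $Y_0=(I+E')(\ker E''\cap\ker R'')$. ∎

## 5. Families of exact solutions

An *amplitude* is a bounded measurable function $a_\zeta(x)$ on $\mathcal Z\times\mathbb R^n$ that vanishes for $|x|\ge3$ and satisfies

$$\sup_\zeta\ \operatorname*{ess\,sup}_{y}\ \|a_\zeta\|_{H^1(y+\Pi_\zeta)}<\infty.\tag{5.1}$$

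No regularity in $y$ or $\zeta$ is required. It is *adapted to $L$* if $\mathcal T_\zeta a_\zeta=0$ in $B_2$ for all $\zeta$. In this section constants may depend on $a$.

Fix a smooth $\vartheta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put

$$\kappa=T^{1/4},\qquad a^\kappa_\zeta=\vartheta(|D|/\kappa)a_\zeta.$$

These functions are uniformly bounded in $L^\infty\cap L^2$, and they satisfy (5.1) uniformly by Minkowski's inequality. For each $\zeta$, as $T\to\infty$, we have $a_\zeta^\kappa\to a_\zeta$ almost everywhere and $\nabla_za_\zeta^\kappa\to\nabla_za_\zeta$ in $L^2$. Dominated convergence gives

$$\int_{\mathcal Z}\|\mathcal T_\zeta(a^\kappa_\zeta-a_\zeta)\|_2^2\,d\zeta\to0.\tag{5.2}$$

Choose $J\asymp(T/\kappa)^{n-2}$ unit vectors $\omega_l^0\perp e_1$ that are $10\kappa/T$-separated. Put $\omega_l=O\omega_l^0$ and $\zeta_l=\theta+i\omega_l$. Each $\zeta_l$ is uniformly distributed in $\mathcal Z$. Let $\mathcal D_l$ be the ball of radius $\kappa$ about $0$ in $\Pi_{\zeta_l}^\perp$. On $H=\bigoplus_lL^2(\mathcal D_l)$ define

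$$U_ah=\sum_{l=1}^J\int_{\mathcal D_l}e^{i(\tau\omega_l+k)\cdot x}\,a^\kappa_{\zeta_l}(x)\,h_l(k)\,dk .$$

The total measure of the balls $\mathcal D_l$ is $c_TN$, where $c_T\asymp1$ is not random.

We claim that

$$\|U_a\|_X+|U_a|_X\lesssim1.\tag{5.3}$$

The $l$-th summand has the form $e^{i\tau\omega_l\cdot x}f_l(y)a^\kappa_{\zeta_l}(x)$ with $\|f_l\|_2\asymp\|h_l\|_2$. Its spectrum lies in $B(\tau\omega_l,3\kappa)$. These balls are disjoint, so the summands are orthogonal in $X$. For $|\eta|\le3\kappa$, (3.1) gives $d(\tau\omega_l+\eta)\lesssim|\zeta_l\cdot\eta|+1$. The squared $X$ norm of the summand is therefore at most

$$C\int|f_l(y)|^2\,\|a^\kappa_{\zeta_l}\|^2_{H^1(y+\Pi_{\zeta_l})}\,dy\lesssim\|h_l\|_2^2.$$

For the same reason, each column $e^{i(\tau\omega_l+k)\cdot x}a^\kappa_{\zeta_l}$ has $X$ norm $\lesssim\|a_{\zeta_l}\|_2+\|\nabla_za_{\zeta_l}\|_2\lesssim1$. This proves (5.3).

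**Proposition 8.** *Let $a$ be adapted to $L$. There is a constant $K_a$ such that, for every $\varepsilon>0$, on an event whose probability tends to $1$ as $T\to\infty$, there is an operator $U:H\to X$ with*

$$L_\tau U=0\ \text{ in }B_2,\qquad\|U\|_X+|U|_X\le K_a,\qquad|U-U_a|_X\le\varepsilon.$$

It will be essential that $K_a$ does not depend on $\varepsilon$.

*Proof.* Let $r=e^{ik\cdot x}a^\kappa_{\zeta_l}$ with $k\in\mathcal D_l$. Then $\|r\|_\infty\lesssim1$, $\|\nabla r\|_\infty\lesssim\kappa$ and $\|\Delta r\|_2\lesssim\kappa^2$. For any $c'\in C_c^\infty$, writing $c=c'+(c-c')$ gives

$$\|Lr\|_Y\le C_{c'}\kappa^2/T+C\|c-c'\|_2 .$$

Hence $\|Lr\|_Y\to0$ uniformly in $l,k,O$.

Let $Z:H\to Y$ be the operator with columns

$$e^{i\tau\omega_l\cdot x}\big(\tau1_{B_2}e^{ik\cdot x}\mathcal T_{\zeta_l}a^\kappa_{\zeta_l}+Lr\big).$$

Since $\zeta_l\cdot k=0$, (4.1) shows that $L_\tau U_a=Z$ in $B_2$. By (3.2) and (5.2), $\mathbb E|Z|_Y^2\to0$.

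Apply Proposition 7 with a parameter $\varepsilon_1\in(0,1)$. The event $|Z|_Y\le\varepsilon_1/C_{\varepsilon_1}$ has probability tending to $1$. On this event $|RZ|_X\le\varepsilon_1$, so $RZ$ has at most $\varepsilon_1N$ singular values above $1$. There is therefore a closed subspace of $H$, of codimension at most $2\varepsilon_1N$, on which $Zh\in Y_0$ and $\|RZh\|_X\le\|h\|$.

Let $P$ be the orthogonal projection onto this subspace, and set $U=(U_a-RZ)P$. Then $L_\tau U=0$ in $B_2$, and

$$\|U\|_X\le\|U_a\|_X+1,\qquad|U|_X\le|U_a|_X+1,\qquad|U-U_a|_X\le\varepsilon_1+\sqrt{2\varepsilon_1}\,\|U_a\|_X.$$

Use (5.3) and take $\varepsilon_1$ small. ∎

## 6. An averaged trace inequality

**Proposition 9.** *Let $L$ and $\tilde L$ each be $-\Delta$ plus a lower order operator, and let $F\in L^n$ be supported in $B_1$. For each large $T$ there is a random variable $\Xi\ge0$ with $\mathbb E\,\Xi\le C\|F\|_n$ such that*

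$$|\operatorname{tr}((\operatorname{div}F)U,\tilde U)|\le\Xi$$

*for all $U,\tilde U:H\to X$ satisfying*

$$L_\tau U=\tilde L_{-\tau}\tilde U=0\ \text{ in }B_2,\qquad\|U\|_X,\ |U|_X,\ \|\tilde U\|_X,\ |\tilde U|_X\le1.$$

*The constant $C$ depends only on $n,L,\tilde L$.*

Lemma 5 alone gives this with a logarithmic loss in $T$. We remove the loss by using the equation once.

*Proof.* Put $f=\operatorname{div}F$, $S=\chi U$ and $\tilde S=\chi\tilde U$. We must bound $\operatorname{tr}(fS,\tilde S)$. The equation for $U$ gives

$$p(D)S=W_\tau U\ \text{ on }\mathbb R^n,\qquad W=[-\Delta,\chi]-\chi M,\tag{6.1}$$

and $W$ is a fixed lower order operator.

Write $f_{\le\lambda}=\vartheta(|D|/\lambda)f$ and $Q_{\le\mu}=\vartheta(d(D)/\mu)$. The subscript $>$ denotes the complementary piece. Put $Q_1=Q_{\le1}$ and $Q_\mu=Q_{\le\mu}-Q_{\le\mu/2}$ for $\mu\ge2$. The indices $\mu,\mu',\rho$ run over $1,2,4,\dots$ We have

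$$\|Q_\mu S\|_2\lesssim\mu^{-1},\qquad\sum_\mu\mu^2|Q_\mu S|_2^2\lesssim1,\tag{6.2}$$

and the same bounds hold for $\tilde S$.

Multiplication by $f$ or $\bar f$ is a lower order operator. By (3.4) and the remark after (3.2), the terms containing $Q_{>T/8}S$ or $Q_{>T/8}\tilde S$ contribute $O(\|F\|_n)$. It remains to sum

$$t(\mu',\mu;g)=|\operatorname{tr}(gQ_\mu S,Q_{\mu'}\tilde S)|,$$

with $g=f$, over $\mu,\mu'\le T/8$. Interchanging the two families and replacing $\theta$ by $-\theta$, we may restrict to $\mu'\le\mu$.

**Step 1: the basic averaged bound.** Let $g\in\dot H^{-1}$ be nonrandom, and put $\Xi_1(\mu',\mu;g)=\mathcal K(\mu,\mu';\hat g)/(\mu\mu')$. Suppose the range of $S'$ has spectrum in $\{d\le2\mu\}$. Using the operator norm of $Q_{\mu'}\tilde S$ and Lemma 5, we get

$$|\operatorname{tr}(gS',Q_{\mu'}\tilde S)|\lesssim\Xi_1\cdot\mu|S'|_2,\qquad\mathbb E\,\Xi_1^2\lesssim\|g\|_{\dot H^{-1}}^2.\tag{6.3}$$

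This handles $\mu=1$. For $\mu\ge2$, let $\rho_\mu$ be the largest dyadic number not exceeding $\mu^{1/(4n+4)}$. Decompose

$$f=\sum_{\rho\le\rho_\mu}f^{\mu,\rho}+f_{>\rho_\mu\mu},\tag{6.4}$$

where $f^{\mu,1}=f_{\le\mu}$ and $f^{\mu,\rho}=f_{\le\rho\mu}-f_{\le\rho\mu/2}$ for $\rho\ge2$.

**Step 2: a gain in $\mu'$.** We have $f^{\mu,\rho}=\rho\mu\,\Psi(D/(\rho\mu))\cdot F$, where $\Psi$ is one of two fixed $C_c^\infty$ symbols vanishing at $0$. By the Littlewood–Paley inequality,

$$\Phi_\rho=\Big(\sum_\mu\mu^{-2}|f^{\mu,\rho}|^2\Big)^{1/2}\quad\text{satisfies}\quad\|\Phi_\rho\|_n\lesssim\rho\|F\|_n.$$

Cauchy–Schwarz in $\mu$, (6.2) and (3.4) give

$$\sum_\mu t(\mu',\mu;f^{\mu,\rho})\lesssim|\Phi_\rho Q_{\mu'}\tilde S|_2\lesssim\rho\,(\mu')^{-\delta}\|F\|_n.\tag{6.5}$$

**Step 3: a gain in $\rho$.** Let $g$ be either $f^{\mu,\rho}$ with $2\le\rho\le\rho_\mu$, or $f_{>\rho\mu}$ with $\rho=\rho_\mu$. In both cases $g=\operatorname{div}G$, where $\|G\|_n\lesssim\|F\|_n$ and $G$ has spectrum in $\{|k|\ge\rho\mu/2\}$.

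Put $\nu=\rho^{1/2}$. Split $W=W^{lo}+W^{hi}$ by writing each coefficient as $w=w^{lo}+w^{hi}$, with $w^{lo}=w_{\le\rho\mu/16}$. Let $m_\mu$ be the symbol of $Q_\mu$ divided by $p$. By (6.1), $Q_\mu S=S_1+S_2+S_3$, where

$$S_1=m_\mu(D)W_\tau Q_{>\nu}U,\quad S_2=m_\mu(D)W^{hi}_\tau Q_{\le\nu}U,\quad S_3=m_\mu(D)W^{lo}_\tau Q_{\le\nu}U.$$

On the support of $m_\mu$ we have $\mu/2\le d\le2\mu\le T/4$. There $|\partial^\alpha d|\lesssim\mu^{1-|\alpha|}$, $|p|\asymp T\mu$, $|\nabla p|\lesssim T$ and $|\nabla^2p|\lesssim1$. Consequently

$$|\partial^\alpha m_\mu|\lesssim T^{-1}\mu^{-1-|\alpha|}.\tag{6.6}$$

*The term $S_1$.* For fixed $\rho$, almost orthogonality in $\mu$ and (3.4) give

$$\sum_\mu\mu^2|S_1|_2^2\lesssim|W_\tau Q_{>\nu}U|_Y^2\lesssim\rho^{-\delta}.\tag{6.7}$$

*The term $S_2$.* Let $h_2=1_{|k|\ge\rho\mu/16}\sum_w|\hat w|$, the sum being over the coefficients of $W$. By (6.6) and $\|U\|_2\le1$,

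$$\mu|S_2|_2\lesssim\Xi_2(\mu,\rho):=\mathcal K(\nu,\mu;h_2).$$

The coefficients lie in $L^2$, so for fixed $\rho$ Lemma 5 gives

$$\mathbb E\sum_\mu\Xi_2^2\lesssim\nu^2\sum_w\int\frac{|\hat w(k)|^2}{|k|^2}\sum_{\mu\le16|k|/\rho}\mu^2\,dk\lesssim\rho^{-1}.\tag{6.8}$$

*The term $S_3$.* Here we average the kernel of the whole product $g\,m_\mu(D)W^{lo}_\tau$. To do so we dominate it by a nonrandom kernel, using the familiar Coifman–Meyer device of writing a multiplier as an average of translations.

The operator $W_\tau^{lo}$ is a finite sum of terms $\pm\sigma_1(D)w^{lo}\sigma_2(D)$. In each term one $\sigma_j$ equals $1$, and the other is $1$ or a component of $i\xi+\tau\theta$. For $d(\xi)\le2\nu$, the corresponding Fourier kernel is a constant times

$$\int\hat g(\eta-\xi-k)\,\Lambda_\xi(k)\,\widehat{w^{lo}}(k)\,dk,$$

where

$$\Lambda_\xi(k)=m_\mu(\xi+k)\,\sigma_1(\xi+k)\,\sigma_2(\xi)\,\vartheta\big(|k|/(\rho\mu)\big).$$

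By (6.6), $|\partial_k^\alpha\Lambda_\xi|\lesssim\mu^{-1-|\alpha|}$. The support of $\Lambda_\xi$ has volume $\lesssim(\rho\mu)^n$. Integration by parts therefore gives

$$\Lambda_\xi(k)=\int\lambda_\xi(v)e^{-iv\cdot k}\,dv,\qquad|\lambda_\xi(v)|\lesssim\mu^{-1}(\rho\mu)^n(1+\mu|v|)^{-n-1},$$

uniformly in $\xi,\tau,\theta$. So the kernel of the product is bounded by $Ch_3(\eta-\xi)$, where

$$h_3=\mu^{-1}\rho^n\sum_w\int\frac{\mu^n}{(1+\mu|v|)^{n+1}}\,\big|\widehat{g\,w_v}\big|\,dv,\qquad w_v=w^{lo}(\cdot-v).$$

The function $h_3$ is not random.

Now $gw_v=\operatorname{div}(Gw_v)-G\cdot\nabla w_v$, and the last term has spectrum in $\{|k|\ge\rho\mu/4\}$. The inequalities of Hölder and Bernstein yield

$$\|gw_v\|_{\dot H^{-1}}\lesssim\|G\|_n\|w^{lo}\|_{2n/(n-2)}\lesssim(\rho\mu)^{1/2}\|F\|_n.$$

For $n\ge4$ the last step uses $w\in L^2\cap L^n$. For $n=3$ it uses Bernstein's inequality from $L^3$ to $L^6$.

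Since $\|U\|_2\le1$ and $|Q_{\mu'}\tilde S|_2\lesssim1/\mu'$, we have

$$|\operatorname{tr}(gS_3,Q_{\mu'}\tilde S)|\lesssim\Xi_3:=\mathcal K(\nu,\mu';h_3)/\mu'.$$

Lemma 5, Minkowski's inequality and $\rho\le\rho_\mu$ give

$$\mathbb E\,\Xi_3\lesssim\nu\,\mu^{-1}\rho^n(\rho\mu)^{1/2}\|F\|_n=\rho^{n+1}\mu^{-1/2}\|F\|_n\le\mu^{-1/4}\|F\|_n.\tag{6.9}$$

Applying (6.3) to $S_1$ and $S_2$, we conclude that

$$t(\mu',\mu;g)\lesssim\Xi_1\cdot\big(\mu|S_1|_2+\Xi_2\big)+\Xi_3.\tag{6.10}$$

**Step 4: summation.** For each $\mu$ there are $O(\log^2(2\mu))$ choices of $\mu'$ and $g$. By (6.9), the sum of all the terms $\Xi_3$ has expectation $O(\|F\|_n)$. We divide the other contributions from (6.4) into three groups.

(i) *The pieces $f^{\mu,\rho}$ with $\mu'\ge\rho^{2/\delta}$.* These include all pieces with $\rho=1$. By (6.5), their total is $\lesssim\sum_\rho\rho^{-1}\|F\|_n\lesssim\|F\|_n$.

(ii) *The pieces $f^{\mu,\rho}$ with $\mu'<\rho^{2/\delta}$.* Fix $\rho\ge2$ and $\mu'$. By (6.7), the sum over $\mu$ of the first term in (6.10) is at most

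$$C\Big(\sum_\mu\Xi_1^2\Big)^{1/2}\Big(\rho^{-\delta/2}+\Big(\sum_\mu\Xi_2^2\Big)^{1/2}\Big).$$

We have $\sum_\mu\|f^{\mu,\rho}\|_{\dot H^{-1}}^2\lesssim\|F\|_2^2\lesssim\|F\|_n^2$. By (6.3) and (6.8), the expectation of the displayed quantity is $\lesssim\rho^{-\delta/2}\|F\|_n$. There are $O(\log\rho)$ values of $\mu'$, so the sum over $\mu'$ and $\rho$ converges.

(iii) *The pieces $f_{>\rho_\mu\mu}$.* The first term in (6.10) is $\lesssim\Xi_1\cdot(\rho_\mu^{-\delta/2}+\Xi_2)$, which has expectation $\lesssim\rho_\mu^{-\delta/2}\|F\|_n$. This decays like a power of $\mu$, so it is summable over $\mu'\le\mu$.

None of these majorants depends on $U$ or $\tilde U$. Their sum is the required $\Xi$. ∎

## 7. Proof of Theorem 1

Write $L_1,L_2$ in the form (2.1), so that $\beta_j=-iA_j$. Let $\phi_{j,\zeta}$ be given by (4.2). Let $\mathcal P$ be the space of pairs $(\zeta,y)$ with $y\perp\Pi_\zeta$, with measure $dy\,d\zeta$. Using Borel representatives of the $A_j$, define

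$$\mathcal P_m=\Big\{(\zeta,y):\int_{y+\Pi_\zeta}|A_1|^n+|A_2|^n\le m\Big\}.$$

By Fubini's theorem, these sets exhaust $\mathcal P$ up to a null set.

Let $g$ be any bounded measurable function on $\mathcal P$ that vanishes outside some $\mathcal P_m$. On the planes of $\mathcal P_m$ put

$$a_\zeta=\chi_1\,g(\zeta,y)\,e^{\phi_{1,\zeta}},\qquad\tilde a_\zeta=\chi_1\,e^{-\phi_{2,\zeta}},$$

and put $a_\zeta=\tilde a_\zeta=0$ on the other planes. By (4.3) both are amplitudes, and $a$ is adapted to $L_1$.

The conjugate $\overline{\tilde a_\zeta}$ solves the transport equation of $L_2^*$ for the vector $-\bar\zeta=-\theta+i\omega$. Replacing $\theta$ by $-\theta$ changes neither $X$ nor $H$, so Proposition 8 applies to both amplitudes.

Write $U_0=U_a$ and $\tilde U_0=U_{\overline{\tilde a}}$. For each $\varepsilon\in(0,1)$, on an event of probability tending to $1$, we obtain $U,\tilde U$ such that

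$$(L_1)_\tau U=(L_2^*)_{-\tau}\tilde U=0\ \text{ in }B_2,\qquad|U-U_0|_X+|\tilde U-\tilde U_0|_X\le\varepsilon.\tag{7.1}$$

The norms $\|\cdot\|_X$ and $|\cdot|_X$ of all four operators are bounded independently of $\varepsilon$ and $T$.

### The magnetic field

We regard $M=L_1-L_2=\chi(L_1-L_2)$ as a lower order operator, with $\beta=\beta_M=\beta_1-\beta_2$. Lemma 3(a) and (b) give $\operatorname{tr}(M_\tau U,\tilde U)=0$. By (3.2), (3.4) and (7.1),

$$\tau^{-1}|\operatorname{tr}(M_\tau U_0,\tilde U_0)|\lesssim\varepsilon^\delta.$$

We compute this trace from the columns. By (4.1),

$$\frac{\operatorname{tr}(M_\tau U_0,\tilde U_0)}{2c_T\tau}=\frac1J\sum_l\int(\zeta_l\cdot\beta)\,a^\kappa_{\zeta_l}\tilde a^\kappa_{\zeta_l}\,dx+O(\kappa/T).$$

The right side is uniformly bounded, so the exceptional event contributes $o(1)$ to its expectation. Take expectations, let $T\to\infty$, and then let $\varepsilon\to0$. With $\phi=\phi_{1,\zeta}-\phi_{2,\zeta}$, we obtain

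$$\int_{\mathcal P}g(\zeta,y)\int_{y+\Pi_\zeta}(\zeta\cdot\beta)e^{\phi}\,dz\,dy\,d\zeta=0.$$

Since $g$ and $m$ are arbitrary, the inner integral vanishes for almost every $(\zeta,y)$.

We remove the exponential as Eskin and Ralston did [ER]. On each such plane,

$$(\zeta\cdot\beta)(e^\phi-1)=\zeta\cdot\nabla(e^\phi-1-\phi).$$

For $|z|>1$ the function $e^\phi-1-\phi$ is holomorphic, and it is $O(|z|^{-2})$ at infinity. So the right side integrates to zero. It follows that $\int_{y+\Pi_\zeta}\zeta\cdot\beta=0$ for almost every $(\zeta,y)$.

Take the Fourier transform in $y$. Since $\hat\beta$ is continuous, $\zeta\cdot\hat\beta(k)=0$ for all $\zeta\in\mathcal Z$ and all $k\perp\Pi_\zeta$. Because $n\ge3$, every unit vector $\theta\perp k$ is the real part of such a $\zeta$. Using both $\zeta$ and $\bar\zeta$ gives $\theta\cdot\hat\beta(k)=0$.

Thus $\hat\beta(k)$ is parallel to $k$, and $A_1-A_2=\nabla\psi$ for some $\psi\in W^{1,n}_{loc}(\mathbb R^n)$. The function $\psi$ is constant outside a ball $B_r\supset\overline\Omega$ with $r<1$. We take this constant to be zero.

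### The electric potential

By Lemma 3(c), $L_1$ matches $L_{A_1,q_2}$. Replace $L_2$ by this operator and repeat the construction of (7.1). Now $\phi_{1,\zeta}=\phi_{2,\zeta}$, so $a_\zeta\tilde a_\zeta=g(\zeta,y)$ in $B_2$. With $q=q_1-q_2$, Lemma 3(b) gives

$$\operatorname{tr}(qU,\tilde U)=0.\tag{7.2}$$

Write $q=\operatorname{div}F_0$, where $F_0=F_1-F_2+\nabla\Delta^{-1}(V_1-V_2)\in L^n(\mathbb R^n)$. This field is harmonic outside $\overline\Omega$. For a radial mollifier $\varrho_t$ supported in $B_t$, put

$$q^t=q*\varrho_t,\qquad F^t=F_0-F_0*\varrho_t.$$

Then $q=q^t+\operatorname{div}F^t$, and $\|F^t\|_n\to0$ as $t\to0$. For small $t$ we have $q^t\in C_c^\infty(B_1)$, and $F^t$ is supported in $B_1$ by the mean value property.

Apply Proposition 9 to $F^t$, after dividing $U$ and $\tilde U$ by the bound on their norms. Together with (7.1) and (7.2), it gives

$$|\operatorname{tr}(q^tU_0,\tilde U_0)|\le C_g\big(\varepsilon\|q^t\|_\infty+\Xi\big),\qquad\mathbb E\,\Xi\lesssim\|F^t\|_n,$$

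where $C_g$ does not depend on $t,\varepsilon,T$. The trace on the left equals $c_TJ^{-1}\sum_l\int q^ta^\kappa_{\zeta_l}\tilde a^\kappa_{\zeta_l}$, which is uniformly bounded for fixed $t$. Take expectations, let $T\to\infty$, and then let $\varepsilon\to0$. This gives

$$\Big|\int_{\mathcal P}g\,\mathcal Rq^t\Big|\le C_g\|F^t\|_n,\qquad\text{where }\ \mathcal Rf(\zeta,y)=\int_{y+\Pi_\zeta}f .\tag{7.3}$$

Plancherel's theorem in $y$ and polar coordinates show that $\|\mathcal Rf\|_{L^2(\mathcal P)}=c_n\|f\|_{\dot H^{-1}}$ with $c_n>0$. Since $F^t\to0$ in $L^2$, the functions $\mathcal Rq^t$ converge in $L^2(\mathcal P)$. They all vanish for $|y|\ge1$.

By (7.3), their limit integrates to zero against every admissible $g$, so it is zero. Hence $\|q^t\|_{\dot H^{-1}}\to0$, and $q=0$. ∎

## 8. Proof of Corollary 2

With $A=ib/2$, $F=-b/2$ and $V=|b|^2/4$, we have

$$\mathfrak B(u,v)=\int_\Omega\nabla u\cdot\nabla v+(b\cdot\nabla u)v.$$

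Suppose $b_1$ and $b_2$ have the same Cauchy data. Theorem 1 gives $b_1-b_2=\nabla h$ with $h\in W^{1,n}(\mathbb R^n)$ real and compactly supported. The equality $q_1=q_2$ becomes

$$-\Delta h+b_0\cdot\nabla h=0\ \text{ in }\mathbb R^n,\qquad b_0=(b_1+b_2)/2.$$

We finish with the usual proof of the weak maximum principle. Suppose $\operatorname{ess\,sup}h>0$. For $0<t<\operatorname{ess\,sup}h$, test the equation with $h_t=(h-t)_+$. Sobolev's inequality gives

$$0<\|\nabla h_t\|_2^2\le C\|b_0\|_{L^n(\{h>t,\ \nabla h\ne0\})}\|\nabla h_t\|_2^2.$$

The measure of $\{h>t,\ \nabla h\neq0\}$ tends to zero as $t\uparrow\operatorname{ess\,sup}h$, which is a contradiction. The same argument applies to $-h$. So $h=0$ and $b_1=b_2$. ∎
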